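\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\Le}{\mathcal L_\ep}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bV}{\mathbf V}
\newcommand{\ii}{{\rm i}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Beyond the two-scale limit: operator approximations and eigenvalue statistics inside the resonance bands of random high-contrast media}
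\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an elliptic operator with critical contrast $\ep^2$ in a bounded domain of $\RR^d$, $d=2,3$, whose soft inclusions have independent random stiffnesses. The resonances of the inclusions fill a band, in which Zhikov's function $\beta$ has non-real boundary values. We determine the behaviour of the operator inside this band. The two-scale approximation of the resolvent in the stiff phase is valid, in operator norm, if and only if the imaginary part of the spectral parameter is much larger than $\ep^d$. On the scale $\ep^d$, real frequencies included, we prove norm-resolvent convergence in law to a random self-adjoint operator built on a Poisson process. This operator depends on the microstructure only through the homogenised matrix and the number $\beta(\lambda+\ii0)$. As a consequence, the response to a macroscopic force is asymptotically Cauchy distributed, and the eigenvalues converge to a stationary point process with level repulsion. Each eigenfunction is carried essentially by boundedly many inclusions, yet keeps a positive share of its mass in every subdomain.
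\end{abstract}

{\bf Keywords:} High-contrast homogenisation, random resonators, norm-resolvent approximations, eigenvalue statistics

\section{Introduction}

\subsection{Motivation, background and discussion of the main results}

A composite of soft inclusions in a stiff matrix can act on long waves as neither constituent does, because the inclusions resonate. The standard model is the operator
\[
\Le=-\nabla\cdot a_\ep\nabla,
\]
where $a_\ep$ equals $1$ in a connected matrix and is of order $\ep^2$ in inclusions of size and spacing $\ep$. For identical periodic inclusions the theory is very precise. The limit spectrum was identified in \cite{HL,Zh1,Zh2}, and Zhikov showed that, for a spectral parameter $z$, the field in the matrix is governed by
\begin{equation}\label{homeq}
-\nabla\cdot A^{\rm hom}\nabla u-\beta(z)\,u=f,
\end{equation}
where $\beta$ has poles at the resonances. Norm-resolvent estimates followed in \cite{CC,CEK}. Our starting point is the work of Cooper, Kamotski and Smyshlyaev \cite[Section 7.2]{CKS}. They approximate the resolvent to order $\ep$ by that of the two-scale limit operator, placed between a connecting operator and its adjoint, and they deduce asymptotics of eigenvalues and eigenfunctions.

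Real resonators are never identical, and a small random detuning changes the picture. Each pole of $\beta$ spreads into a \emph{resonance band}, which contains of the order of $\ep^{-d}$ eigenvalues of $\Le$. For $\lambda$ in this band $\beta(\lambda+\ii0)$ is not real. Equation \eqref{homeq} then predicts dissipation in a medium that has none, and the limit operator has continuous spectrum even in a bounded domain. So the two-scale limit can describe neither the individual eigenvalues and eigenfunctions in the band, nor the response at a real frequency. What replaces it?

The existing stochastic theory stops short of this question. Homogenisation at a fixed spectral parameter outside the spectrum was proved in \cite{BMP,CCV1}, and with sharp error estimates by Bonhomme, Duerinckx and Gloria \cite{BDG}. Cherdantsev, Cherednichenko and Vel\v{c}i\'c \cite{CCV1,CCV2} found the Hausdorff limit of the spectra. In \cite{CCV1} they also pointed to the continuous spectrum, and to the absence of a stochastic norm-resolvent theory. Bouchitt\'e, Bourel and Manca \cite{BBM} homogenised lossy random rods and only afterwards let the losses vanish. Anderson localisation for a related model is studied in \cite{CT}.

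We answer the question for periodically placed inclusions with independent random stiffnesses. Let $\lambda$ lie in a resonance band.
\begin{itemize}
\item \emph{The range of validity of homogenisation.} At $z=\lambda+\ii\eta$, equation \eqref{homeq} approximates the resolvent in the stiff phase, in operator norm, if and only if $\eta\gg\ep^d$ (Theorem \ref{thm.hom}, Corollary \ref{cor}). An absorption slightly larger than the level spacing is thus both necessary and sufficient.
\item \emph{The limit beyond that range.} The operator $\ep^{-d}(\Le-\lambda)$ converges in law, in the norm-resolvent sense and up to a constant factor, to a random self-adjoint operator $\cH$ (Theorems \ref{thm.H} and \ref{thm.conv}). Formally
\[
\cH_{nn}=\zeta_n,\qquad \cH_{nn'}=-G(x_n,x_{n'})\quad(n\ne n'),
\]
where $(x_n,\zeta_n)$ is a Poisson process of positions and detunings, and $G$ is the homogenised Green function. The stiff-phase resolvent converges as well, at real frequencies too, to the resolvent of a medium with a dense random set of point scatterers. The limit is universal: it depends on the inclusions and on the disorder only through $A^{\rm hom}$ and $\beta(\lambda+\ii0)$.
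\item \emph{Its properties.} The response at a real frequency does not self-average. It is Cauchy distributed, and the real and imaginary parts of the homogenised response are its centre and its width. The eigenvalues repel each other, so their limit is not a Poisson process. The eigenfunctions are neither spread over a positive fraction of the inclusions nor localised near a point (Theorem \ref{thm.prop}).
\end{itemize}
To our knowledge this is the first description of individual eigenvalues and eigenfunctions inside a random resonance band.

\subsection{The approach and related work}

Floquet--Bloch theory is not available, and near the real axis there is no useful deterministic resolvent bound. We rewrite the problem exactly as a multiple scattering system of Foldy type \cite{Fo}; for a rigorous use of such systems with non-resonant obstacles see \cite{FOT}. An inclusion with detuning $\zeta$, measured in level spacings, scatters with strength about $1/\zeta$. Finitely many inclusions scatter strongly, and these are treated by linear algebra.

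The difficulty lies in the others. Their total absolute strength diverges logarithmically, and for $d=3$ the loops in the scattering series have unbounded variance. We group them into dyadic layers and prove that each layer, between two propagators, is small by cancellation. Two neighbouring factors of the series cannot both use this gain, since they share a propagator. We therefore estimate every term twice, using the odd and then the even factors, and take the geometric mean. The result is a summable majorant which is uniform in $\ep$.

The closest precedent for the limit object is the rank-one model of Aizenman, Shamis and Warzel \cite{ASW} on the complete graph. There all couplings are equal, and the limit is the \v{S}eba process, named after \cite{Se}, which is given by a scalar equation. Here the coupling has infinite rank and a singular kernel, and no such equation exists. Our derivation of the Cauchy law from stationarity follows Aizenman and Warzel \cite{AW}. Our proof of level repulsion uses the determinant identity of Minami \cite{Mi}, with the integral evaluated exactly. By contrast, random point interactions in the localised regime have Poisson statistics \cite{HKK}.

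\subsection{Structure of the article}

Section \ref{s.form} contains the assumptions and the main theorems. The reduction to multiple scattering is carried out in Section \ref{s.red}, and the key uniform estimates are proved in Section \ref{s.weak}. They are applied to $\eta\gg\ep^d$ in Section \ref{s.above}, and to the critical scale in Section \ref{s.crit}. Section \ref{s.prop} studies the limit operator. A deterministic homogenisation estimate is proved in Appendix A.

\section{Problem formulation and main theorems}\label{s.form}

\subsection{The medium and its two-scale limit}

Let $d\in\{2,3\}$, let $\Omega\subset\RR^d$ be a bounded connected Lipschitz domain, and let $\square=(-\frac12,\frac12)^d$. Let $B$ be a Lipschitz domain with $\overline B\subset\square$ and $\square\setminus\overline B$ connected. Put
\[
Q_j=\ep(j+\square),\qquad B_j=\ep(j+B),\qquad I=\{j\in\mathbb Z^d:\ Q_j\subset\Omega\}.
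\]
The matrix is $M=\Omega\setminus\bigcup_{j\in I}\overline{B_j}$, and $\chi_\ep$ is its characteristic function. We take $a_\ep=1$ in $M$ and $a_\ep=\ep^2\kappa_j$ in $B_j$, and impose the Dirichlet condition on $\partial\Omega$. Our first assumption is:
\begin{itemize}
\item[(H1)] The $\kappa_j$ are independent copies of a random variable $\kappa$, which has a bounded density supported in $[\kappa_-,\kappa_+]\subset(0,\infty)$.
\end{itemize}
Let $\mu_k$ be the Dirichlet eigenvalues of $-\Delta$ in $B$, repeated according to multiplicity. Let $\alpha_k$ be the integrals of corresponding real orthonormal eigenfunctions. We fix one eigenvalue $\mu=\mu_{k_0}$, with eigenfunction $\varphi$ and integral $\alpha$, and a number $\lambda>0$ such that:
\begin{itemize}
\item[(H2)] $\alpha\neq0$; the density $\rho$ of $\kappa\mu$ is H\"older continuous near $\lambda$ and $\rho(\lambda)>0$; and $\lambda\notin[\kappa_-\mu_k,\kappa_+\mu_k]$ for $k\ne k_0$.
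\end{itemize}
For example, (H2) holds throughout the interior of the first band if $\kappa$ is uniformly distributed and $\kappa_+/\kappa_-<\mu_2/\mu_1$.

Zhikov's function is
\[
\beta(z)=z+z^2\sum_k\alpha_k^2\,\E\frac1{\kappa\mu_k-z}.
\]
By (H2) and Privalov's theorem, $\mathfrak m(z):=\E(\kappa\mu-z)^{-1}$ and $\beta$ are H\"older continuous near the segment $\lambda+\ii[0,1]$ in the closed upper half-plane. We set
\begin{equation}\label{param}
\beta_0=\beta(\lambda+\ii0),\qquad \nu=\frac{\im\beta_0}{\pi}=\lambda^2\alpha^2\rho(\lambda),\qquad \vartheta=\exp\frac{\re\beta_0}{\nu},\qquad h=\lambda^2\alpha^2\ep^d .
\end{equation}
Since $\sum\alpha_k^2=|B|<1$ and $\beta(z)=(1-|B|)z+\sum_k\alpha_k^2\,\E\frac{z\kappa\mu_k}{\kappa\mu_k-z}$, the function $\im\beta$ has a positive lower bound on that segment.

Let $A^{\rm hom}$ be the homogenised matrix of the perforated medium (see Appendix A), and let $\mathcal A=-\nabla\cdot A^{\rm hom}\nabla$ with the Dirichlet condition. Put $G=\mathcal A^{-1}$ and $G_b=(\mathcal A-b)^{-1}$. By the maximum principle, $0\le G(x,y)\le C|x-y|^{-1}$ if $d=3$, and $0\le G(x,y)\le C(1+|\log|x-y||)$ if $d=2$. Hence, uniformly in $y$ and $j$,
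\begin{equation}\label{green}
\int_\Omega G(x,y)^{5/2}dx\le C,\qquad \int_{Q_j}G(x,y)^2dx\le C\ep .
\end{equation}
Throughout, $C$ and $c$ are positive constants independent of $\ep$, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\begin{theorem}\label{thm.hom}
Assume (H1)--(H2). Let $z=\lambda+\ii\eta$ with $\ep^d\le\eta\le1$. Then, with probability at least $1-C(\ep^d/\eta)^c$,
\[
\big\|\chi_\ep\big((\Le-z)^{-1}-G_{\beta(z)}\big)\chi_\ep\big\|\le C(\ep^d/\eta)^c,
\]
where $C$ and $c$ do not depend on $\eta$.
\end{theorem}

\subsection{The limit operator}

Let $\Pi$ be the Poisson process on $\Omega\times\RR$ with intensity $\nu\,dx\,d\zeta$. Put $[\zeta]=\max\{-\zeta,\zeta/\vartheta\}$, and number the points $(x_n,\zeta_n)$ of $\Pi$ in the order of increasing $[\zeta_n]$. On the finitely many points with $[\zeta_n]\le\Lambda$, that is $-\Lambda\le\zeta_n\le\vartheta\Lambda$, define
\[
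\cH^\Lambda_{nn}=\zeta_n,\qquad \cH^\Lambda_{nn'}=-G(x_n,x_{n'})\quad(n\neq n'),\qquad \Gamma q=\sum_nq_nG(\cdot,x_n).
\]
Let $R^\Lambda(w)$ be $(\cH^\Lambda-w)^{-1}$, extended by zero to $\ell^2=\ell^2(\NN)$, and let
\[
\cG^\Lambda(w)=G+\Gamma R^\Lambda(w)\Gamma^*.
\]
This is the Green operator of $\mathcal A$ with point scatterers of strengths $(\zeta_n-w)^{-1}$. The asymmetry of the cut-off carries the real part of $\beta_0$: for $\im w>0$ the mean potential $\nu\int_{-\Lambda}^{\vartheta\Lambda}(\zeta-w)^{-1}d\zeta$ tends to $\nu(\log\vartheta+\ii\pi)=\beta_0$.

\begin{theorem}\label{thm.H}
Almost surely there exist a self-adjoint operator $\cH$ in $\ell^2$ with Hilbert--Schmidt resolvent $R(w)$, and a meromorphic function $\cG(w)$ whose values are Hilbert--Schmidt operators in $L^2(\Omega)$, such that for all $w\notin\Sp\cH$
\[
\|R^\Lambda(w)-R(w)\|_2+\|\cG^\Lambda(w)-\cG(w)\|_2\to0\qquad\text{as }\Lambda=2^m\to\infty .
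\]
Any given $w\in\CC$ is almost surely outside $\Sp\cH$.
\end{theorem}

Let $\varphi_j(x)=\ep^{-d/2}\varphi(x/\ep-j)$ be the resonant mode of $B_j$, extended by zero. A numbering $j_1,j_2,\dots$ of $I$ defines a connecting operator $\mathcal J_\ep:L^2(\Omega)\to\ell^2$ by $(\mathcal J_\ep f)_n=(f,\varphi_{j_n})$, with zeros for $n>|I|$. The main result is the following.

\begin{theorem}\label{thm.conv}
Assume (H1)--(H2). There are random numberings of $I$, and couplings of the medium with $\Pi$, for which the following convergences hold in probability as $\ep\to0$. For each $n$, $\ep j_n\to x_n$. For each $w\in\CC$ and deterministic $z=\lambda+hw+o(h)$,
\begin{gather}
\big\|h(\Le-z)^{-1}-\mathcal J_\ep^*(\cH-w)^{-1}\mathcal J_\ep\big\|\to0,\label{conv1}\\
\big\|\chi_\ep\big((\Le-z)^{-1}-\cG(w)\big)\chi_\ep\big\|\to0.\label{conv2}
\end{gather}
In particular, the point process $h^{-1}(\Sp\Le-\lambda)$ converges in law to $\Sp\cH$, counting multiplicities. The spectral projections for bounded intervals converge in the sense of \eqref{conv1}.
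\end{theorem}

\begin{theorem}\label{thm.prop}
The limit objects have the following properties.
\begin{itemize}
\item[(i)] For $0\ne f\in L^2(\Omega)$, the variable $(\cG(0)f,f)$ has the Cauchy distribution with centre $\re(G_{\beta_0}f,f)$ and width $\im(G_{\beta_0}f,f)$. For every $w$, almost surely $\cG(w)\ne G_{\beta_0}$.
\item[(ii)] $\Sp\cH$ is a stationary point process of intensity $\nu|\Omega|$, and all eigenvalues are almost surely simple. The number $N_y$ of eigenvalues in $[-y,y]$ satisfies
\[
\E\,N_y(N_y-1)=o(y^2)\qquad\text{as }y\to0 .
\]
In particular $\Sp\cH$ is not a Poisson process.
\item[(iii)] Almost surely, every eigenvector $\psi$ of $\cH$ has $\psi(n)\ne0$ for all $n$.
\end{itemize}
\end{theorem}

By Theorem \ref{thm.conv}, an eigenfunction of $\Le$ with eigenvalue within $O(\ep^d)$ of $\lambda$ is close in $L^2$ to $\sum_n\psi(n)\varphi_{j_n}$, for an eigenvector $\psi\in\ell^2$. Thus all but an arbitrarily small part of its mass lies in boundedly many inclusions. On the other hand the $x_n$ are dense in $\Omega$, so by (iii) its limiting mass in every open set is positive.

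\begin{corollary}\label{cor}
Assume (H1)--(H2).
\begin{itemize}
\item[(a)] For $z=\lambda+\ii\eta_\ep$ with $0\le\eta_\ep\le1$, the norm in Theorem \ref{thm.hom} tends to zero in probability if and only if $\eta_\ep/\ep^d\to\infty$. (For $\eta_\ep=0$, $\beta(z)$ means $\beta_0$.)
\item[(b)] The response $\big((\Le-\lambda)^{-1}\chi_\ep f,\chi_\ep f\big)$ converges in law to $(1-|B|)^2$ times the Cauchy variable of Theorem \ref{thm.prop}(i).
\end{itemize}
\end{corollary}

\begin{proof}
The sufficiency in (a) is Theorem \ref{thm.hom}. If $\eta_\ep/\ep^d\not\to\infty$, then $\eta_\ep/h\to y<\infty$ along a subsequence. Since $\chi_\ep\rightharpoonup1-|B|$, we have $(Z\chi_\ep f,\chi_\ep g)\to(1-|B|)^2(Zf,g)$ for every compact $Z$. Use \eqref{conv2} and Theorem \ref{thm.prop}(i), with $Z=\cG(\ii y)-G_{\beta_0}$ for (a) and $Z=\cG(0)$ for (b).
\end{proof}

\begin{remark}
We do not treat random shapes or positions of the inclusions, unbounded domains, or resonances with $\alpha=0$. The exponent $c$ in Theorem \ref{thm.hom} is not optimised.
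\end{remark}

\section{Reduction to a multiple scattering problem}\label{s.red}

Let $X\subset H^1_0(\Omega)$ consist of the functions which are harmonic in every $B_j$. Harmonic functions minimise the Dirichlet integral, so the extension theorem \cite[Proposition 4.3]{Zh2} gives $\int_{B_j}|\nabla U|^2\le C\int_{Q_j\setminus B_j}|\nabla U|^2$ for $U\in X$. Hence the forms
\[
\mathfrak a(U,\Phi)=\int_M\nabla U\cdot\overline{\nabla\Phi},\qquad \mathfrak a'(U,\Phi)=\int_\Omega a_\ep\nabla U\cdot\overline{\nabla\Phi}
\]
are uniformly coercive on $X$, and $\mathfrak a\le\mathfrak a'\le(1+C\ep^2)\mathfrak a$ there. Define $S:H^{-1}(\Omega)\to X$ by $\mathfrak a(Sf,\Phi)=\langle f,\Phi\rangle$ for all $\Phi\in X$, and define $S'$ likewise from $\mathfrak a'$. Then $S$ is deterministic, and as maps $H^{-1}\to H^1_0$
\begin{equation}\label{SS}
\|S\|\le C,\qquad\|S'-S\|\le C\ep^2 .
\end{equation}
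The function $\pi_j=\alpha^{-1}\ep^{-d/2}\varphi_j$ has integral $1$. By the embedding $H^1_0\subset L^6$,
\begin{equation}\label{sigma}
\|\pi_j\|_{H^{-1}}\le C\ep^{-1/2},\qquad\text{and so}\qquad 0\le\sigma_j:=(S\pi_j,\pi_j)\le C\ep^{-1}.
\end{equation}
Let $\mathsf PU=\sum_{j\in I}(U,\pi_j)1_{Q_j}$, and let $P$ be the orthogonal projection of $L^2(\Omega)$ onto the span of the $1_{Q_j}$, $j\in I$. The next lemma is proved in Appendix A.

\begin{lemma}\label{lem.per}
Each of $S$, $\mathsf PS$, $S\mathsf P^*$, $\mathsf PS\mathsf P^*$ and $PG$ differs from $G$ by at most $C\ep^c$ in the Hilbert--Schmidt norm on $L^2(\Omega)$.
\end{lemma}

We now eliminate the non-resonant modes. Let $\mathcal N$ be the operator in $L^2(\Omega)$ which vanishes on $L^2(M)$ and on each $\varphi_j$, and which equals the Dirichlet resolvent $(-\ep^2\kappa_j\Delta-z)^{-1}$ on $L^2(B_j)\ominus\varphi_j$. By (H2) it is uniformly bounded when $\re z$ is close to $\lambda$. Put $\mathcal V=z+z^2\mathcal N$. This operator acts separately in each cell, its part in $Q_j$ depends only on $\kappa_j$, and
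\begin{equation}\label{meanV}
\ep^{-d}\,\E(\mathcal V1_{Q_j},1_{Q_j})=\beta(z)-z^2\alpha^2\mathfrak m(z).
\end{equation}
The right-hand side is understood as the sum defining $\beta$ with the term $k_0$ omitted, so it is analytic near $\lambda$.

The space $H^1_0(\Omega)$ is the $\mathfrak a'$-orthogonal sum of $X$ and the spaces $H_0^1(B_j)$. Testing $(\Le-z)u=f$ with each summand, we find that
\begin{equation}\label{u}
u=U+\frac1{z\alpha\ep^{d/2}}\sum_jq_j\varphi_j+\mathcal N(zU+f),
\end{equation}
where $U\in X$ and $q\in\CC^I$ solve
\[
U=S'\Big(\mathcal VU+F+\sum_jq_j\pi_j\Big),\qquad \frac{\kappa_j\mu-z}{z^2\alpha^2\ep^d}\,q_j=(U,\pi_j)+g_j,
\]
with the data
\begin{equation}\label{data}
F=(1+z\mathcal N)f,\qquad g_j=\frac{(f,\varphi_j)}{z\alpha\ep^{d/2}} .
\end{equation}

The self-interaction $\sigma_j$ is large, and we absorb it into the scattering strength. Let $y_j=(U,\pi_j)-\sigma_jq_j$ and
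\begin{equation}\label{t}
t_j=\frac{z^2\alpha^2\ep^d}{\kappa_j\mu-z-z^2\alpha^2\ep^d\sigma_j}.
\end{equation}
In the space $\mathfrak H=L^2(\Omega)\oplus\ell^2(I)$ define
\[
\Theta U=\big(U,((U,\pi_j))_j\big),\qquad \bK=\Theta S'\Theta^*-0\oplus\diag(\sigma_j).
\]
The problem then becomes
\begin{equation}\label{sys}
(U,y)=\bK(\mathcal VU+F,\ q),\qquad q_j=t_j(y_j+g_j).
\end{equation}
If \eqref{sys} has a solution for all $(F,g)\in\mathfrak H$, then $\Le-z$ is onto. In that case $z\notin\Sp\Le$ and the solution is unique. We denote the map $(F,g)\mapsto(U,q)$ by $\mathcal R_\ep(z)$, and its block $F\mapsto U$ by $\cG_\ep(z)$. By \eqref{u} and \eqref{data},
\begin{equation}\label{compress}
\chi_\ep(\Le-z)^{-1}\chi_\ep=\chi_\ep\cG_\ep(z)\chi_\ep .
\end{equation}

\section{Uniform estimates for weak scatterers}\label{s.weak}

\subsection{Weights and the model kernel}

We regard $\mathfrak H$ as $L^2$ on the disjoint union $\Omega\sqcup I$, with counting measure on $I$. Choose auxiliary points $x_j$ uniformly in $Q_j$, independently of each other and of the medium. Put $\hat a=a$ for $a\in\Omega$, and $\hat a=x_a$ for $a\in I$. Let $\bK^0$ have the kernel $K^0(a,b)=G(\hat a,\hat b)$, except that $K^0(j,j)=0$ for $j\in I$.

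A \emph{weight} is an operator $D=1\oplus\diag(D(j))$, where $D(j)$ is a function of $\kappa_j$ such that
\[
0\le D(j)\le1,\qquad \E D(j)^2\le C\ep^d .
\]

\begin{lemma}\label{lem.K}
For any weights $D,D'$ one has $\E\|D\bK^0D'\|_2^2\le C$ and $\E\|D(\bK-\bK^0)D'\|_2^2\le C\ep^c$.
\end{lemma}

\begin{proof}
For a deterministic $k\in L^2(\Omega\times\Omega)$ and $i\ne j$, independence gives
\[
\E\,D(i)^2D'(j)^2|k(x_i,x_j)|^2\le C\int_{Q_i\times Q_j}|k|^2 .
\]
The same bound holds with one or both variables in $\Omega$. Taking $k=G$ proves the first claim.

The operator $\Theta S\Theta^*-0\oplus\diag(\sigma_j)$ has zero diagonal on $I$. Its other entries are the values at $(\hat a,\hat b)$ of the kernels of $S$, $\mathsf PS$, $S\mathsf P^*$ and $\mathsf PS\mathsf P^*$. By Lemma \ref{lem.per}, its difference from $\bK^0$ satisfies the second bound.

It remains to treat $D\Theta(S'-S)\Theta^*D'$. The embedding $H^1_0\subset L^2$ has singular values $O(n^{-1/d})$, so it lies in the Schatten class of order $4$. By \eqref{sigma}, the norm of $D\Theta:H^1_0\to\mathfrak H$ in that class is at most $C\ep^{-1/2}(1+\sum_jD(j)^2)^{1/2}$. Also $\E(\sum_jD(j)^2)^2\le C$. Now \eqref{SS} gives $\E\|D\Theta(S'-S)\Theta^*D'\|_2^2\le C\ep^2$.
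\end{proof}

\subsection{Cancellation within one layer}

Let $2\le L\le C\ep^{-d}$, and write $n_m=2^m$. Let $\mathcal M$ be a set of integers $m$ with $L\le n_m\le C\ep^{-d}$. Suppose we are given disjoint sets $\Sigma_m\subset I$, $m\in\mathcal M$, called \emph{layers}, such that $\kappa_j$ alone decides whether $j\in\Sigma_m$. Suppose also that we have deterministic numbers $b$ and $c_{m,j}$, and put $c_m=\sum_jc_{m,j}1_{Q_j}$. We require the following.
\begin{itemize}
\item[(A1)] $\Pb(j\in\Sigma_m)\le Cn_m\ep^d$, and $|t_j|\le C/n_m$ for $j\in\Sigma_m$.
\item[(A2)] $\big|c_{m,j}-\ep^{-d}\,\E(t_j1_{j\in\Sigma_m})\big|\le C/n_m$.
\item[(A3)] $\mathcal W:=\mathcal V-b+\sum_mc_m$ satisfies $\|\mathcal W\|\le C$ and $\|P(\E\mathcal W)P\|\le C\ep^c$.
\end{itemize}
Note that $|c_{m,j}|\le C$ by (A1)--(A2). We add an index $*$, with $n_*=\ep^{-d}$, and put
\[
\bV_m=(-c_m)\oplus\diag(t_j1_{j\in\Sigma_m}),\qquad \bV_*=\mathcal W\oplus0 .
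\]
Then
\begin{equation}\label{V}
\bV:=\sum_{m\in\mathcal M\cup\{*\}}\bV_m=(\mathcal V-b)\oplus\diag\big(t_j1_{j\in\bigcup\Sigma_m}\big).
\end{equation}
Each term factorises as $\bV_m=D_mJ_mD_m$ with $\|J_m\|\le C$. Here the weights are $D_m=1\oplus\diag(n_m^{-1/2}1_{j\in\Sigma_m})$ and $D_*=1\oplus0$, while $J_m=(-c_m)\oplus\diag(n_mt_j1_{j\in\Sigma_m})$ and $J_*=\bV_*$.

\begin{proposition}\label{prop.layer}
Assume (A1)--(A3). There is $\delta>0$ such that, for all weights $D,D'$ and all $m\in\mathcal M\cup\{*\}$,
\[
\E\|D\bK\bV_m\bK D'\|_2\le Cn_m^{-5\delta}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem.K}, the factorisation of $\bV_m$ and the Cauchy--Schwarz inequality, replacing $\bK$ by $\bK^0$ costs at most $C\ep^c\le Cn_m^{-c/d}$. Let $k(a,a')$ be the kernel of $\bK^0\bV_m\bK^0$. Let $\E'$ be the expectation conditional on $(\kappa_j,x_j)$ for those $j\in I$ which belong to $\{a,a'\}$. For $p=2$ and $p=5/4$ we shall find deterministic functions $\Phi_p$ with
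\begin{equation}\label{Phi}
\E'|k(a,a')|^p\le\Phi_p(\hat a,\hat a'),\qquad \iint\Phi_2(x,x')\,dx\,dx'+\int\Phi_{5/4}(x,x)\,dx\le Cn_m^{-c}.
\end{equation}

This suffices. Indeed, as in Lemma \ref{lem.K}, the weighted kernel without its diagonal on $I$ has expected squared Hilbert--Schmidt norm at most $C\iint\Phi_2$. For the diagonal we bound the $\ell^2$ norm by the $\ell^{5/4}$ norm. Since $\E(D(j)D'(j))^{5/4}\le C\ep^d$,
\[
\E\sum_j|D(j)D'(j)k(j,j)|^{5/4}\le C\int\Phi_{5/4}(x,x)\,dx .
\]

\emph{Proof of \eqref{Phi} for $m\in\mathcal M$.} Put $\phi(x)=G(\hat a,x)G(x,\hat a')$. Then $k(a,a')=\sum_{j\in I}Y_j$, where
\[
Y_j=t_j1_{j\in\Sigma_m}1_{j\notin\{a,a'\}}\,\phi(x_j)-c_{m,j}\int_{Q_j}\phi .
\]
The $Y_j$ are conditionally independent. By (A1), H\"older's inequality and $\ep^d\le C/n_m$,
\[
\E'|Y_j|^p\le Cn_m^{1-p}\int_{Q_j}|\phi|^p\qquad\text{for all }j.
\]
By (A2), $|\E'Y_j|\le Cn_m^{-1}\int_{Q_j}|\phi|$ for $j\notin\{a,a'\}$.

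The von Bahr--Esseen inequality \cite{BE} states that $\E|\sum Z_j|^p\le C\sum\E|Z_j|^p$ for independent centred $Z_j$ and $1\le p\le2$. We apply it to the centred $Y_j$ with $j\notin\{a,a'\}$, and estimate the remaining terms, at most two, separately. This gives the first bound in \eqref{Phi} with
\[
\Phi_p(x,x')=Cn_m^{1-p}\int_\Omega G(x,\xi)^pG(\xi,x')^p\,d\xi .
\]
By \eqref{green}, $\iint\Phi_2\le Cn_m^{-1}$ and $\Phi_{5/4}(x,x)\le Cn_m^{-1/4}$.

\emph{Proof of \eqref{Phi} for $m=*$.} Now $k(a,a')=(\mathcal Wv',v)$, with $v=G(\cdot,\hat a)$ and $v'=G(\cdot,\hat a')$. The part $((\mathcal W-\E\mathcal W)v',v)$ is a sum of contributions of the cells, bounded by $C\|v\|_{L^2(Q_j)}\|v'\|_{L^2(Q_j)}$. By \eqref{green}, the sum of the squares of these bounds is at most $C\ep$. The contributions with $j\notin\{a,a'\}$ are conditionally independent and centred. So this part has conditional second moment at most $C\ep$.

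By (A3), $|((\E\mathcal W)v',v)|\le C(\ep^c+e(\hat a)+e(\hat a'))$, where $e(x)=\|(1-P)G(\cdot,x)\|$. By Lemma \ref{lem.per}, $\int e^2\le C\ep^c$. We may therefore take $\Phi_2(x,x')=C(\ep^c+e(x)^2+e(x')^2)$ and $\Phi_{5/4}=\Phi_2^{5/8}$.
\end{proof}

\subsection{Summation of the scattering series}

Fix one more weight $D_0$, with positive entries, and note that $n_0=1$. For $k,l\in\mathcal M\cup\{*,0\}$ put $A_{kl}=D_k\bK D_l$, and let
\begin{equation}\label{Xi}
\Xi=1+\sum_{k,l}(n_kn_l)^{-\delta}\Big(\|A_{kl}\|_2+\sum_{m\ne0}n_m^{4\delta}\|A_{km}J_mA_{ml}\|_2\Big).
\end{equation}
By Lemma \ref{lem.K} and Proposition \ref{prop.layer}, $\E\,\Xi\le C$.

\begin{proposition}\label{prop.series}
Assume (A1)--(A3). For all $r\ge1$ and $m_1,\dots,m_r\in\mathcal M\cup\{*\}$,
\begin{equation}\label{word}
\|A_{0m_1}J_{m_1}A_{m_1m_2}\cdots J_{m_r}A_{m_r0}\|_2\le(C\,\Xi)^{r+1}\prod_{i=1}^rn_{m_i}^{-\delta}.
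\end{equation}
Let $L$ be large enough. On the event $\Xi\le L^{\delta/3}$, whose probability is at least $1-CL^{-\delta/3}$, the series
\[
\bK'=\bK+\bK\bV\bK+\bK\bV\bK\bV\bK+\cdots
\]
converges. Its sum satisfies $\bK'=\bK+\bK\bV\bK'$ and $\|D_0(\bK'-\bK)D_0\|_2\le CL^{-\delta/3}$.
\end{proposition}

\begin{proof}
By \eqref{Xi},
\[
\|A_{kl}\|_2\le\Xi\,(n_kn_l)^\delta,\qquad \|A_{km}J_mA_{ml}\|_2\le\Xi\,(n_kn_l)^\delta n_m^{-4\delta}.
\]
In the product \eqref{word}, group each $J_{m_i}$ with odd $i$ together with its two neighbours. These groups do not overlap, and each index $m_i$ with even $i$ occurs as an outer index of exactly two factors. So the product is bounded by
\[
(C\,\Xi)^{r+1}\prod_{i\text{ odd}}n_{m_i}^{-4\delta}\prod_{i\text{ even}}n_{m_i}^{2\delta}.
\]
Grouping around the even $i$ gives the same bound with the parities exchanged. The geometric mean of the two bounds is \eqref{word}.

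The product in \eqref{word} equals $D_0\bK\bV_{m_1}\bK\cdots\bV_{m_r}\bK D_0$, and $\sum_{m\ne0}n_m^{-\delta}\le CL^{-\delta}$. On the stated event, the sum over all $r\geq 1$ and all indices is therefore at most $\sum_{r\ge1}(C\,\Xi)^{r+1}(CL^{-\delta})^r\le CL^{-\delta/3}$. The bound on the probability is Markov's inequality.
\end{proof}

\section{The case of absorption above the level spacing}\label{s.above}

In view of \eqref{compress}, Theorem \ref{thm.hom} follows from the next statement.

\begin{proposition}\label{prop.hom}
For $z=\lambda+\ii\eta$ with $\ep^d\le\eta\le1$, one has $\|\cG_\ep(z)-G_{\beta(z)}\|_2\le C(\ep^d/\eta)^c$ with probability at least $1-C(\ep^d/\eta)^c$.
\end{proposition}

\begin{proof}
We may assume that $\eta\ep^{-d}$ is large. The denominator in \eqref{t} is $\kappa_j\mu-z_j$, where $z_j=z+z^2\alpha^2\ep^d\sigma_j$. By \eqref{sigma}, $\im z_j\ge\eta$ and $|z_j-z|\le C\ep$. Hence $c\ep^d\le|t_j|\le C\ep^d/\eta$. Take
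\[
\Sigma_m=\{j:\ 2^{-m-1}<|t_j|\le2^{-m}\},\qquad c_{m,j}=\ep^{-d}\,\E(t_j1_{j\in\Sigma_m}),\qquad b=\beta(z),\qquad L=c\,\eta\,\ep^{-d}.
\]
The layers cover $I$. Condition (A1) holds because $\rho$ is bounded, and (A2) is trivial. Further,
\[
\sum_mc_{m,j}=z^2\alpha^2\mathfrak m(z_j)=z^2\alpha^2\mathfrak m(z)+O(\ep^c),
\]
so (A3) follows from \eqref{meanV}.

Apply Proposition \ref{prop.series} with $D_0=1\oplus\ep^{d/2}$, and let $K'$ be the block of $\bK'$ acting in $L^2(\Omega)$. The corresponding block of $\bK$ is $S'$. By \eqref{SS} and Lemma \ref{lem.per}, $\|K'-G\|_2\le CL^{-c}$ with probability at least $1-CL^{-c}$.

By \eqref{V}, the pair $(U,y)=\bK'(F+bU,0)$ solves \eqref{sys} with $g=0$. The operator $(1-bG)^{-1}=1+bG_b$ is uniformly bounded, since $\im b\ge c$. So for large $L$ we obtain $\cG_\ep(z)=(1-bK')^{-1}K'$, and
\[
\cG_\ep(z)-G_b=(1-bK')^{-1}(K'-G)(1-bG)^{-1}.\qedhere
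\]
\end{proof}

\section{The case of a spectral parameter on the scale of the level spacing}\label{s.crit}

Fix $w\in\CC$ and $s\in\RR$, and let $z=\lambda+h(s+w)+o(h)$. Theorem \ref{thm.conv} needs only $s=0$; a general $s$ will give stationarity in Section \ref{s.prop}. Constants may now depend on $s$ and $w$.

\subsection{Detunings and layers}

Define the detunings by
\[
\zeta_j=\frac{\kappa_j\mu-\lambda_j}{h},\qquad\lambda_j=\lambda+h(s+\sigma_j)=\lambda+O(\ep).
\]
By \eqref{t}, $t_j^{-1}=(\lambda/z)^2\big(\zeta_j+\sigma_j-w+o(1)\big)-\sigma_j$. We have $(\lambda/z)^2=1+O(\ep^d)$, $|\zeta_j|\le C\ep^{-d}$ and $\sigma_j\le C\ep^{-1}$. Therefore
\begin{equation}\label{tz}
|t_j^{-1}-\zeta_j|\le C,\qquad\text{and}\qquad t_j^{-1}-(\zeta_j-w)\to0\ \text{ uniformly for bounded }\zeta_j .
\end{equation}

Let $L$ be a power of $2$, not smaller than a large constant $L_0$, and let $\ep\le1/L$. The \emph{strong} scatterers form the set $\Sigma=\{j:[\zeta_j]\le L\}$. For $n_m>L$ put
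\[
\Sigma_m=\{j:\ 2^{m-1}<[\zeta_j]\le2^m\},\qquad c_{m,j}=\ep^{-d}\,\E(\zeta_j^{-1}1_{j\in\Sigma_m}),\qquad b=0 .
\]
The density of $\zeta_j$ is at most $C\ep^d$, and $|t_j-\zeta_j^{-1}|\le C\zeta_j^{-2}$ outside $\Sigma$. This gives (A1) and (A2). By (H2) and \eqref{param},
\begin{align*}
\sum_mc_{m,j}&=\lambda^2\alpha^2\int_{\RR\setminus[-hL,\,\vartheta hL]}\rho(\lambda_j+\xi)\,\frac{d\xi}{\xi}\\
&=\lambda^2\alpha^2\big(\re\mathfrak m(\lambda+\ii0)-\rho(\lambda)\log\vartheta\big)+O(\ep^c)
=\lambda^2\alpha^2\re\mathfrak m(\lambda+\ii0)-\re\beta_0+O(\ep^c).
\end{align*}
Up to $O(\ep^c)$ this cancels \eqref{meanV}, so (A3) holds. All constants are independent of $L$. As the outer weight we take
\[
D_0=1\oplus\diag\big((1+|\zeta_j|)^{-3/4}\big).
\]

\subsection{Coupling with the Poisson process}

Fix $\Lambda$ and consider the points $(x_j,\zeta_j)$ with $[\zeta_j]\le\Lambda$. Each cell independently contributes at most one point, with probability $O(\Lambda\ep^d)$. The intensity on $Q_j\times[-\Lambda,\vartheta\Lambda]$ is $\lambda^2\alpha^2\rho(\lambda_j+h\zeta)$, which tends to $\nu$ uniformly.

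Such a process lies within total variation distance $O(\Lambda^2\ep^d)$ of the Poisson process with the same intensity, by the cell-by-cell coupling of Bernoulli and Poisson variables. Hence it converges in total variation to the restriction of $\Pi$. We can thus choose $\Lambda_\ep\to\infty$ and couplings for which the two processes coincide on $\{[\zeta]\le\Lambda_\ep\}$ with probability tending to $1$.

Number $I$ in the order of increasing $[\zeta_j]$. This identifies $\ell^2(I)$ with a subspace of $\ell^2$, and gives $\ep j_n\to x_n$. All operators are extended by zero to $L^2(\Omega)\oplus\ell^2$.

We mark by a superscript $\Pi$ the analogous objects for the Poisson process. The kernel $\bK^\Pi$ is defined like $\bK^0$. The sets $\Sigma,\Sigma_m$ and the weights $D_0,D_m$ are given by the same formulas. The strengths are $t_n=(\zeta_n-w)^{-1}$; there is no index $*$; and $c_m=0$.

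\begin{lemma}\label{lem.blocks}
For fixed $k,l,m\ne*$, one has $\|A_{kl}-A^\Pi_{kl}\|_2\to0$ and $\|J_m-J_m^\Pi\|\to0$ in probability. The variable $\Xi^\Pi$, defined by \eqref{Xi} with all layers $n_m>L_0$, is integrable.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.K} we may replace $\bK$ by $\bK^0$. With probability tending to $1$, the entries of the two matrices then agree wherever only points with $[\zeta]\le\Lambda_\ep$ are involved. The other points enter only through $D_0$. In either model they contribute $O(\Lambda_\ep^{-1/2})$ to the expected squared norm, because $\int_{[\zeta]>\Lambda}(1+|\zeta|)^{-3/2}d\zeta=O(\Lambda^{-1/2})$.

The convergence of $J_m$ follows from \eqref{tz} and from $c_{m,j}\to\nu\int_{2^{m-1}<[\zeta]\le2^m}\zeta^{-1}d\zeta=0$, uniformly in $j$. By Fatou's lemma, the expectation bounds of Lemma \ref{lem.K} and Proposition \ref{prop.layer} pass to the Poisson blocks. Hence $\E\,\Xi^\Pi<\infty$.
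\end{proof}

The proof of \eqref{word} is purely algebraic, so it applies to the Poisson blocks. Thus on the event $\Xi^\Pi\le L^{\delta/3}$ the series for $\mathbf M^\Pi=D_0^\Pi\bK'^{\,\Pi}D_0^\Pi$ converges, and $\|\mathbf M^\Pi\|\le C\,\Xi^\Pi$. Almost surely this event occurs for all large $L$.

Put $\mathbf M=D_0\bK'D_0$, and suppose that $\Xi\le L^{\delta/3}$ too. The majorant \eqref{word} is summable uniformly in $\ep$, and the terms containing $*$ carry the factor $n_*^{-\delta}\to0$. Every other term converges by Lemma \ref{lem.blocks}. Therefore, for fixed $L$,
\begin{equation}\label{M}
\|\mathbf M-\mathbf M^\Pi\|_2\to0\quad\text{in probability on the event}\quad\{\Xi\le L^{\delta/3},\ \Xi^\Pi\le L^{\delta/3}\}.
\end{equation}
The probability of this event is at least $1-CL^{-\delta/3}$.

\subsection{Adding the strong scatterers}

Let $\mathsf E$ be the embedding of $\CC^\Sigma$, and put
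\[
\mathsf T=1\oplus\diag(t_j1_{j\notin\Sigma}),\qquad\mathsf T_0=0\oplus\diag(t_j1_{j\notin\Sigma}),\qquad\mathsf N=\diag(t_j^{-1})_{j\in\Sigma}-\mathsf E^*\bK'\mathsf E .
\]
Write $\mathbf f=(F,g)$. If $\mathsf N$ is invertible, define
\begin{equation}\label{solve}
q_\Sigma=\mathsf N^{-1}\mathsf E^*(1+\bK'\mathsf T)\mathbf f,\qquad(U,y)=\bK'(\mathsf T\mathbf f+\mathsf Eq_\Sigma),\qquad q_j=t_j(y_j+g_j)\quad(j\notin\Sigma).
\end{equation}
By \eqref{V} and $\bK'=\bK+\bK\bV\bK'$, this solves \eqref{sys}. The definition of $q_\Sigma$ is exactly the second equation of \eqref{sys} for $j\in\Sigma$. Consequently
\begin{equation}\label{R}
\mathcal R_\ep(z)=\mathsf T_0+\mathsf T\bK'\mathsf T+(1+\mathsf T\bK')\,\mathsf E\,\mathsf N^{-1}\mathsf E^*(1+\bK'\mathsf T).
\end{equation}

Here $\bK'=D_0^{-1}\mathbf MD_0^{-1}$ always stands between factors $\mathsf T$, $\mathsf E$ or $\mathsf E^*$. The operator $D_0^{-1}\mathsf E$ has finite rank, and the entries of $\mathsf TD_0^{-1}$ on $\ell^2$ are $O(|\zeta_j|^{-1/4})$. So \eqref{solve} and \eqref{R} make sense for the Poisson process too.

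The matrix $\mathsf N^\Pi$ is almost surely invertible on the event $\Xi^\Pi\le L^{\delta/3}$. To see this, condition on the points outside $\Sigma$ and on the positions of the points in $\Sigma$. This determines $\mathsf E^*\bK'^{\,\Pi}\mathsf E$ whenever its series converges. The determinant of $\mathsf N^\Pi$ is then a non-zero polynomial in the detunings of the points in $\Sigma$, and these have a joint density.

Denote the Poisson version of \eqref{R} by $\mathcal R(w)$. It is a Hilbert--Schmidt operator, since $\sum_{n\notin\Sigma}|t_n|^2<\infty$ almost surely.

\begin{proof}[Proof of Theorem \ref{thm.H}]
Keep only the points with $[\zeta_n]\le\Lambda=2^m$. The system $(U,y)=\bK^\Pi(F,q)$, $q_n=t_n(y_n+g_n)$ then reads $(\cH^\Lambda-w)q=g+\Gamma^*F$, $U=GF+\Gamma q$. Its solution operator is
\[
\mathcal R^\Lambda(w)=\begin{pmatrix}\cG^\Lambda(w)&\Gamma R^\Lambda(w)\\ R^\Lambda(w)\Gamma^*&R^\Lambda(w)\end{pmatrix}.
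\]
It is also given by \eqref{R}, with $\mathsf T$ and $\mathsf T_0$ truncated and with only the layers $n_m\le\Lambda$ retained in the series. By \eqref{word}, for each fixed $w$ we obtain $\|\mathcal R^\Lambda(w)-\mathcal R(w)\|_2\to0$ almost surely. In particular $\mathcal R(w)$ does not depend on $L$.

Take $w=\ii$, and let $R$ be the $\ell^2$ block of $\mathcal R(\ii)$. We claim that $R$ is injective. If $Rg=0$, then \eqref{solve} with $F=0$ gives $q=0$, and so $y=-g$. Thus $-D_0g$ is the $\ell^2$ component of $\mathbf M^\Pi D_0^{-1}\mathsf T(0,g)$. Hence
\[
\|D_0g\|\le C\,\Xi^\Pi L^{-1/4}\|g\|\qquad\text{for all large }L,
\]
and $g=0$.

The identities $R-R^*=2\ii RR^*=2\ii R^*R$ are inherited from $R^\Lambda(\ii)$. So $1+2\ii R$ is unitary and does not have the eigenvalue $1$. It is therefore the Cayley transform of a self-adjoint operator $\cH$, and $R=(\cH-\ii)^{-1}$.

Finally, the resolvent identity gives
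\begin{equation}\label{resid}
\begin{gathered}
R^\Lambda(w)=R^\Lambda(\ii)\big(1-(w-\ii)R^\Lambda(\ii)\big)^{-1},\\
\cG^\Lambda(w)=\cG^\Lambda(\ii)+(w-\ii)\,\Gamma R^\Lambda(\ii)\,\big(1+(w-\ii)R^\Lambda(w)\big)\,R^\Lambda(\ii)\Gamma^*.
\end{gathered}
\end{equation}
The right-hand sides converge simultaneously for all $w\notin\Sp\cH$, and the limits are meromorphic in $w$. For a fixed real $w$, the operators $R^\Lambda(w)$ almost surely remain bounded. So the eigenvalues of $\cH^\Lambda$ stay away from $w$, and $w\notin\Sp\cH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.conv}]
Fix $L$. By \eqref{tz} and the coupling, $\mathsf TD_0^{-1}$ and $D_0^{-1}\mathsf E$ converge in norm, in probability, to their Poisson versions. So does $\mathsf T_0$ in the Hilbert--Schmidt norm, because $\E\sum_{[\zeta_j]>\Lambda}|t_j|^2\le C/\Lambda$. Together with \eqref{M}, this shows that $\mathsf N\to\mathsf N^\Pi$ on the event in \eqref{M}, and we can pass to the limit in \eqref{R} there. As $L$ is arbitrary,
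\begin{equation}\label{main}
\|\mathcal R_\ep(z)-\mathcal R(w)\|_2\to0\quad\text{in probability}.
\end{equation}
With \eqref{compress} this proves \eqref{conv2}.

By \eqref{data}, $\|F\|\le C\|f\|$ and $g=(z\alpha\ep^{d/2})^{-1}\mathcal J_\ep f$. Multiply \eqref{u} by $h$. The contributions of $U$, $F$ and $\mathcal N$ are at most $Ch^{1/2}(1+\|\mathcal R_\ep(z)\|)\|f\|$. What remains is $(\lambda/z)^2\mathcal J_\ep^*R_\ep\mathcal J_\ep f$, where $R_\ep$ is the $\ell^2$ block of $\mathcal R_\ep(z)$. Now \eqref{main} gives \eqref{conv1}.

For the last assertions take $w=\ii$, and use $\mathcal J_\ep$ to identify $L^2(\Omega)$ with a subspace of $\ell^2\oplus\ker\mathcal J_\ep$. Since $\mathcal J_\ep\mathcal J_\ep^*\to1$ strongly and $R(\ii)$ is compact, \eqref{conv1} says that two normal operators are close in norm. They are $(h^{-1}(\Le-\lambda)-\ii)^{-1}$ and $R(\ii)$, both extended by zero. Hence the Riesz projections for the non-zero eigenvalues converge. The endpoints of a given interval are almost surely outside $\Sp\cH$, so the claims follow.
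\end{proof}

\section{Properties of the limit operator}\label{s.prop}

In this section we prove Theorem \ref{thm.prop}.

\subsection{Stationarity and the Cauchy law}

Apply \eqref{main} at $z=\lambda+h(s+w)$ in two ways: with the parameters $(s,w)$, and with $(0,s+w)$. The same operator $\cG_\ep(z)$ then converges in law both to $\cG(w)$ and to $\cG(s+w)$. The same argument applies to the eigenvalues. Hence
\begin{equation}\label{stat}
\cG(w+s)\overset{\rm law}{=}\cG(w),\qquad \Sp\cH-s\overset{\rm law}{=}\Sp\cH\qquad(s\in\RR).
\end{equation}
Next, let $\ep\to0$ in Proposition \ref{prop.hom} with $\eta=hy$. This gives
\begin{equation}\label{infty}
\|\cG(\ii y)-G_{\beta_0}\|_2\to0\quad\text{in probability as }y\to+\infty .
\end{equation}

\begin{proof}[Proof of (i)]
We follow \cite{AW}. For $\im w>0$ one has $\im(\cG(w)f,f)\ge0$. So, for $\tau>0$, the function $w\mapsto\E\exp\big(\ii\tau(\cG(w)f,f)\big)$ is bounded and analytic in the upper half-plane. By \eqref{stat} it does not depend on $\re w$, hence it is constant. By \eqref{infty} the constant is $\exp\big(\ii\tau(G_{\beta_0}f,f)\big)$. Letting $w\to0$, we find that the real variable $(\cG(0)f,f)$ has the stated Cauchy characteristic function.

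The operator $\cG(w)$ is self-adjoint for real $w\notin\Sp\cH$, whereas $G_{\beta_0}$ is not. So the meromorphic function $\cG-G_{\beta_0}$ has only isolated zeros. By Fubini's theorem and \eqref{stat}, the probability of a zero at a given point vanishes.
\end{proof}

\subsection{The interaction of two resonators}

The operator $R^\Lambda(\ii)\Gamma^*$ has the kernel $\mathsf b^\Lambda(x)=R^\Lambda(\ii)\gamma(x)\in\ell^2$, where $\gamma(x)=(G(x,x_n))_{[\zeta_n]\le\Lambda}$. By the proof of Theorem \ref{thm.H}, $\mathsf b^\Lambda$ converges in $L^2(\Omega;\ell^2)$ to some $\mathsf b$. By \eqref{resid}, the kernel of $\cG(w)$ can be taken as
\begin{equation}\label{kernel}
\cG(w;x,x')=\cG(\ii;x,x')+(w-\ii)\,\mathsf b(x)^T\big(1+(w-\ii)R(w)\big)\mathsf b(x').
\end{equation}
For almost every $(x,x')$ this is meromorphic in $w$.

\begin{lemma}\label{lem.nonzero}
Almost surely, $\cG(0;x,x')\ne0$ for almost every $(x,x')$.
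\end{lemma}

\begin{proof}
For fixed $x'$, the function $G_{\beta_0}(\cdot,x')$ is real-analytic and non-trivial in the connected set $\Omega\setminus\{x'\}$. So $G_{\beta_0}(x,x')\ne0$ almost everywhere. By \eqref{infty}, along a sequence $y\to\infty$ we have $\cG(\ii y;x,x')\to G_{\beta_0}(x,x')$ almost surely and almost everywhere.

Hence \eqref{kernel} is not identically zero in $w$, and it is non-zero for almost every real $w$. By \eqref{stat}, the expected measure of the set $\{(x,x'):\cG(w;x,x')=0\}$ is the same for all real $w$. By Fubini's theorem it is zero.
\end{proof}

We use Mecke's formula \cite[Chapter 4]{LP}. It states that the expected sum of a non-negative function $\Psi(p,\Pi)$ over $p\in\Pi$ equals $\nu\int\E\Psi(p,\Pi\cup\{p\})\,dp$, and likewise for ordered pairs of distinct points. In particular, Theorem \ref{thm.H} remains true after adding one or two points to $\Pi$, for almost every choice of them.

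Add the points $(x,\zeta)$ and $(x',\zeta')$, and label them $1$ and $2$. By the Schur complement formula, the corresponding $2\times2$ block of the truncated resolvent is $(\diag(\zeta,\zeta')-\mathsf Z^\Lambda(w))^{-1}$. Here
\[
\mathsf Z^\Lambda_{11}=w+\gamma(x)^TR^\Lambda(w)\gamma(x),\qquad\mathsf Z^\Lambda_{12}=\mathsf Z^\Lambda_{21}=\cG^\Lambda(w;x,x'),
\]
and $\mathsf Z^\Lambda_{22}$ is like $\mathsf Z^\Lambda_{11}$ with $x'$ in place of $x$. These quantities refer to the original process $\Pi$.

As $\Lambda\to\infty$ the block converges. For $\im w>0$ the limit has positive definite imaginary part, so it is invertible. Hence $\mathsf Z^\Lambda$ converges to a meromorphic matrix $\mathsf Z(w)$ which does not depend on $\zeta,\zeta'$, and the block of the limit resolvent is $(\diag(\zeta,\zeta')-\mathsf Z(w))^{-1}$. Passing to a subsequence of $\Lambda$ along which the kernels converge almost everywhere, we obtain
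\begin{equation}\label{Z}
\mathsf Z_{12}(w)=\cG(w;x,x'),\qquad\im\mathsf Z_{11}(w)=\im w\,\Big(1+\big\|(1+(w-\ii)R(w))\,\mathsf b(x)\big\|^2\Big).
\end{equation}
If only the point $(x,\zeta)$ is added, the diagonal entry of the resolvent is $(\zeta-\mathsf Z_{11}(w))^{-1}$.

\begin{proof}[Proof of (ii)]
Stationarity is \eqref{stat}. Let $w=\ii y$ with $y>0$, and let $\omega_k$ be the eigenvalues of $\cH$. Then $\im R(w)$ has the eigenvalues $y/(\omega_k^2+y^2)$. By Mecke's formula,
\[
\E\tr\im R(w)=\nu\int_\Omega\E\int_\RR\im\frac1{\zeta-\mathsf Z_{11}}\,d\zeta\,dx=\pi\nu|\Omega| .
\]
The left-hand side is $\pi$ times the intensity, which is therefore $\nu|\Omega|$.

As in \cite{Mi}, $(\tr\im R)^2-\tr(\im R)^2$ is the sum of the principal $2\times2$ minors of $\im R$ over ordered pairs of distinct points. Hence
\begin{equation}\label{minami}
\frac{\E N_y(N_y-1)}{4y^2}\le\E\sum_{k\ne l}\frac{y}{\omega_k^2+y^2}\,\frac y{\omega_l^2+y^2}=\nu^2\iint\E\iint\frac{\det\im\mathsf Z\ d\zeta\,d\zeta'}{|\det(\diag(\zeta,\zeta')-\mathsf Z)|^2}\,dx\,dx' .
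\end{equation}
Write $a_i=\im\mathsf Z_{ii}$, $\mathsf Z_{12}=p+\ii r$ and $\xi=\zeta'-\re\mathsf Z_{22}$. Integration in $\zeta$ and then in $\xi$ gives
\[
\iint\frac{d\zeta\,d\zeta'}{|\det(\diag(\zeta,\zeta')-\mathsf Z)|^2}=\int\frac{\pi\,d\xi}{a_1(\xi^2+a_2^2)+2pr\xi+a_2(p^2-r^2)}=\frac{\pi^2}{\sqrt{(a_1a_2-r^2)(a_1a_2+p^2)}} .
\]
Since $\det\im\mathsf Z=a_1a_2-r^2$, the right-hand side of \eqref{minami} equals
\[
\pi^2\nu^2\iint\E\sqrt{\frac{\det\im\mathsf Z}{\det\im\mathsf Z+|\mathsf Z_{12}|^2}}\ dx\,dx' .
\]

Now let $y\to0$. Almost surely $0\notin\Sp\cH$, so \eqref{Z} gives $\det\im\mathsf Z\le a_1a_2\to0$. By Lemma \ref{lem.nonzero}, $\mathsf Z_{12}\to\cG(0;x,x')\ne0$. Dominated convergence yields $\E N_y(N_y-1)=o(y^2)$.

Cover a bounded interval by $O(1/y)$ intervals of length $2y$. By stationarity, the probability of a multiple eigenvalue in it is $o(y)$, hence zero. For a Poisson process one would have $\E N_y(N_y-1)=4\nu^2|\Omega|^2y^2$.
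\end{proof}

\begin{proof}[Proof of (iii)]
For the process with two added points,
\[
R_{11}(w)=\Big(\zeta-\mathsf Z_{11}-\frac{\mathsf Z_{12}^2}{\zeta'-\mathsf Z_{22}}\Big)^{-1},\qquad R_{21}(w)=\frac{\mathsf Z_{12}}{\zeta'-\mathsf Z_{22}}\,R_{11}(w).
\]
The factor $\mathsf Z_{12}/(\zeta'-\mathsf Z_{22})$ does not depend on $\zeta$, and by Lemma \ref{lem.nonzero} it has at most countably many zeros. Each of them is a pole of $R_{11}$ for at most one value of $\zeta$. So, for almost every $\zeta$, each pole of $R_{11}$ is a pole of $R_{21}$.

At a simple eigenvalue with normalised eigenvector $\psi$, the two residues are $-|\psi(1)|^2$ and $-\psi(2)\overline{\psi(1)}$. Thus $\psi(1)\ne0$ implies $\psi(2)\ne0$. By Mecke's formula, almost surely this implication holds for all pairs of points of $\Pi$ and all eigenvectors. As $\psi\ne0$, no component vanishes.
\end{proof}

\appendix
\section*{Appendix A}

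We prove Lemma \ref{lem.per} by the classical two-scale expansion. Let $N_k\in H^1_{per}(\square)$ be the correctors of the perforated cell, extended into $B$. Thus $1_{\square\setminus B}(e_k+\nabla N_k)$ is divergence-free, and its mean is $A^{\rm hom}e_k$. Its difference from this mean is the divergence of a skew-symmetric periodic $H^1$ matrix field $\mathsf S_k$.

\emph{Step 1: $\|S-G\|\le C\ep^c$ in $L^2(\Omega)$.} Let $\|f\|=1$ and $u_0=Gf$. In a Lipschitz domain $\|u_0\|_{H^{5/4}}\le C$ by \cite{JK}. Cut $u_0$ off near the boundary and mollify it at the scale $\tau=\ep^{1/5}$. This gives $\phi\in C_0^\infty(\Omega)$, supported at distance at least $\tau$ from $\partial\Omega$, with
\[
\|u_0-\phi\|_{H^1}\le C\tau^{1/4},\qquad\|\phi\|_{C^2}\le C\tau^{-4}.
\]
Put $\phi_1=\phi+\ep\sum_kN_k(x/\ep)\partial_k\phi$, and let $\Phi\in X$. Integrating by parts and using the skew-symmetry of $\mathsf S_k$, we obtain
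\[
\Big|\mathfrak a(\phi_1,\Phi)-\int_\Omega A^{\rm hom}\nabla\phi\cdot\overline{\nabla\Phi}\,\Big|\le C\ep\sum_k\big\|(|N_k|+|\mathsf S_k|)(x/\ep)\,\nabla\partial_k\phi\big\|\,\|\nabla\Phi\|\le C\ep\tau^{-4}\|\nabla\Phi\| .
\]
Let $\tilde\phi_1\in X$ agree with $\phi_1$ in $M$. By Poincar\'e's inequality in each $B_j$, $\|\tilde\phi_1-\phi\|\le C\ep\tau^{-4}$. Since $\int A^{\rm hom}\nabla u_0\cdot\overline{\nabla\Phi}=\mathfrak a(Sf,\Phi)$, coercivity on $X$ gives $\|\tilde\phi_1-Sf\|_{H^1}\le C(\ep\tau^{-4}+\tau^{1/4})$. Hence $\|Sf-u_0\|\le C\ep^{1/20}$.

\emph{Step 2: the Hilbert--Schmidt norm.} The operators $\mathsf P$ and $P$ are uniformly bounded in $L^2(\Omega)$. Poincar\'e's inequality, in the cells and in the boundary layer, gives
\[
\|\mathsf PU-U\|+\|PU-U\|\le C\ep\|\nabla U\|,\qquad U\in H_0^1(\Omega).
\]
By Step 1 and the self-adjointness of $S$, each of the five differences in the lemma has operator norm at most $C\ep^{1/20}$.

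Both $S$ and $G$ factor through $L^2\subset H^{-1}\to H^1_0\subset L^2$, so their singular values are $O(n^{-2/d})$. The $n$-th singular value of each difference is therefore at most $C\min\{\ep^{1/20},n^{-2/3}\}$. The sum of the squares is at most $C\ep^{1/40}$. \qed

\end{document}
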